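\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{definition}
\newtheorem{thmi}{Theorem}
\renewcommand{\thethmi}{\Alph{thmi}}
\newtheorem{cori}[thmi]{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{pps}[lem]{Proposition}
\newtheorem{dfn}[lem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Oo}{\mathcal O}
\newcommand{\M}{\operatorname{M}}
\newcommand{\Bo}{\operatorname{B}_0}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\Zel}{\mathfrak B}

\title{The exponent of the Schur multiplier has no polynomial bound\\ in the exponent of the group.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
No fixed power of the exponent of a finite group bounds the exponent of its Schur multiplier.
For every prime $p$ and all large $h$, the multiplier of the largest finite 2-generator group of exponent $q=p^h$ has exponent at least $q^{ch^{1/10}}$, where $c>0$ is an absolute constant.
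The same growth occurs for Bogomolov multipliers, and for the derived subgroup of a group whose central quotient has exponent dividing $q$.
\end{abstract}

\section{Introduction}
The Schur multiplier $\M(G)=\operatorname{H}^2(G,\mathbb C^\times)$ of a finite group $G$ governs its central extensions and its projective representations.
How large $\exp\M(G)$ can be for a given value of $\exp G$ is an old problem, which restriction to Sylow subgroups reduces to the case of $p$-groups.

\subsection{Upper bounds for exp M(G)}
Moravec \cite{moravec} proved that $\exp\M(G)$ is bounded in terms of $\exp G$ alone, and Mann \cite{mann} that $\exp\Gamma'$ is bounded in terms of $\exp\Gamma/Z(\Gamma)$ for finite $\Gamma$.
Both proofs use Zel'manov's theorem \cite{zelmanov}, by which there is a largest finite 2-generator group $\Zel_q$ of any prime power exponent $q$.
Sambonet \cite{sambonet}, through the unitary cover, and Vaughan-Lee \cite{vl2} made the role of this group explicit: if $G$ has exponent $q$, then
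\begin{equation}\label{eq reduction}
\exp\M(G)\ \ |\ \ q\cdot\exp\M(\Zel_q)\ .
\end{equation}
Vaughan-Lee also identified $\exp\M(\Zel_q)$ as the order of $b^{-q}a^{-q}(ab)^q$ in the multiplier, where $a,b$ are the generators, and found that it equals $q$ for $q=2,3,4,5,7$.

The explicit bounds involve a second invariant.
For odd $p$ one has $\exp\M(G)\mid q^d$, where $d$ is the derived length \cite{sambonet}.
There are also bounds $q^n$ with $n$ logarithmic in the nilpotency class; see \cite{sambonet2} and, for the most recent, Xing and Zheng \cite{xing}.
The question is whether the power of $q$ really has to grow.

\subsection{Conjectures and counterexamples}
The conjecture attributed to Schur, that $\exp\M(G)$ divides $\exp G$, fails in exponent $4$ by Bayes, Kautsky and Wamsley \cite{bayes}, and in exponents $5$ and $9$ by Vaughan-Lee \cite{vl1}.
In these examples, as in those of \cite{vl2}, it fails by a single factor $p$.
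Accordingly, two weaker statements have been conjectured for $p$-groups (see the survey \cite{thomas}):
\begin{equation}\label{eq conjectures}
\exp\M(G)\ \ |\ \ p\cdot\exp G\ ,\qquad\qquad \exp\M(G)\ \ |\ \ (\exp G)^2\ .
\end{equation}
The classes of $\M(G)$ that vanish on all abelian subgroups form the Bogomolov multiplier $\Bo(G)$, an obstruction in Noether's problem \cite{bogomolov}.
For this subgroup Moravec \cite{moravecB} conjectured
\begin{equation}\label{eq bogomolov}
\exp\Bo(G)\ \ |\ \ \exp G\ .
\end{equation}

\section{Results}
We show that the power of $q$ does have to grow.

\begin{thmi}\label{thm main}
There is an absolute constant $h_0$ with the following property.
Let $p$ be any prime, let $q=p^h$ with $h\geq h_0$, and put $c=10^{-5}$. Then:
\begin{enumerate}[i)]
\item $\exp\M(\Zel_q)\geq q^{ch^{1/10}}$.
\item Some finite 2-generator group $G$ of exponent dividing $q$ has $\exp\Bo(G)\geq q^{ch^{1/10}}$.
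\item Some finite 2-generator $p$-group $\Gamma$ has $\exp\Gamma/Z(\Gamma)\mid q$ and $\exp\Gamma'\geq q^{ch^{1/10}}$.
\end{enumerate}
\end{thmi}

\begin{cori}\label{cor no polynomial}
For every $n$ there is $h$ such that, for every prime $p$, some finite 2-generator group $G$ of exponent $p^h$ satisfies $\exp\M(G)>(\exp G)^n$.
\end{cori}

\emph{Comparison with \eqref{eq conjectures} and \eqref{eq bogomolov}}:
these statements are false at every prime, and they remain false if the right-hand side is replaced by any polynomial in $\exp G$.

\emph{Comparison with the upper bounds}:
neither the derived length nor the logarithm of the class can be replaced by a constant.
The exponent of the unitary cover, being a multiple of $\exp\M(G)$, has no polynomial bound either.

We have not tried to optimize the constants.
Since $h_0$ is very large, the theorem says nothing about groups of prime exponent.
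The exact growth of the right-hand side of \eqref{eq reduction} also remains open.

The groups are built by repeatedly dividing a cohomology class.
Passing from $F/R$ to $F/R'R^\tau$, with $F$ free, divides a class by $\tau$, but it may also multiply the exponent by $\tau$.
Our main tool divides by an arbitrarily high power of $\tau$ at essentially the same price.
An element of a pro-$p$ group is \emph{primitive} if it lies outside the Frattini subgroup.

\begin{thmi}\label{thm division}
For an integer $k\geq1$ put
$$r=10^4k^3\ ,\qquad \tau=p^{113r^2}\ ,\qquad Q=p^{kr^2/2}\ ,\qquad E=p^{122kr^3}\ .$$
Let $F$ be a free pro-$p$ group of finite rank, $R$ an open normal subgroup, and $\psi:R\to\Q_p/\Z_p$ an $F$-invariant homomorphism.
Then there are an open normal subgroup $N$ of $F$, contained in $R$, and an $F$-invariant homomorphism $\psi':N\to\Q_p/\Z_p$ such that:
\begin{enumerate}[i)]
\item $\exp R/N$ divides $E$;
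\item every primitive element of $R$ has order exactly $\tau$ modulo $N$;
\item $Q\cdot\psi'(x^\tau)=\psi(x)$ for every primitive element $x$ of $R$.
\end{enumerate}
\end{thmi}

The number $E$ is much larger than $Q$.
However, it does not depend on $R$, and so it is paid only once when the theorem is iterated.

\begin{proof}[\bf Proof of Theorem \ref{thm main}]
We use Lemmas \ref{lem return} and \ref{lem cyclic} below.
Let $F$ be free pro-$p$ on $a,b$, and let $N_0=F^p\gamma_p(F)$.
Map $F$ to the unitriangular matrices over $\F_p$, with indices $0,\ldots,p$, by
$$a\mapsto 1+e_{01}+\cdots+e_{p-2,p-1}\ ,\qquad b\mapsto1+e_{p-1,p}\ .$$
Then $N_0$ is mapped into the centre, $a^p$ and $b^p$ are mapped to $1$, and $(ab)^p$ is not.
Hence there is an $F$-invariant homomorphism $\psi_0:N_0\to\Q_p/\Z_p$ whose value at $a^pb^p(ab)^{-p}$ has order $p$.

Fix $k$, and obtain $(N_{s+1},\psi_{s+1})$ from $(N_s,\psi_s)$ by Theorem \ref{thm division}. Put $q_s=p\tau^s$.
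By ii) and Lemma \ref{lem return}, the $q_s$-th powers of $a$, $b$ and $ab$ are primitive in $N_s$.
Therefore, by iii),
\begin{equation}\label{eq order}
\psi_s\bigl(a^{q_s}b^{q_s}(ab)^{-q_s}\bigr)\quad\text{has order}\quad pQ^s\ .
\end{equation}

Next we bound the exponent.
An element $g\notin N_s$ is primitive in $\gen{g}N_s$.
By Lemma \ref{lem return}, its least power in $N_s$ is primitive in $N_s$, so its order modulo $N_{s+1}$ is $\tau$ times its order modulo $N_s$.
An element of $N_s$ has order dividing $E$ modulo $N_{s+1}$.
By induction, $\exp F/N_s$ divides $E\tau^s$.

Given a large $h$, take $k=\lfloor h^{1/10}/30\rfloor$ and $s=\lceil h/(226r^2)\rceil$.
Then $113r^2+1\leq122kr^3\leq h/4$. It follows that $pE\tau^s$ divides $q$, while
$$Q^s=(\tau^s)^{k/226}\geq q^{k/452}\ .$$
In particular $F^q\leq\Phi(N_s)$.
The element $\delta=a^qb^q(ab)^{-q}$ lies in $F^q\cap F'$, and by \eqref{eq order} the order of $\psi_s(\delta)$ is at least $q^{k/452-1}$.
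This exceeds $q^{ch^{1/10}}$ once $h$ is larger than an absolute constant.

Let $K$ be $F^q$ or $\Phi(N_s)$, and put $\Gamma=F/(K\cap\ker\psi_s)$.
This is a finite central extension of $F/K$, and $\psi_s$ is a faithful character of its kernel.
By \S\ref{section central}, the order of the corresponding class in $\M(F/K)$ is at least that of $\psi_s(\delta)$.
The choice $K=F^q$ gives i) and iii).

Let now $K=\Phi(N_s)$.
If two elements of $F$ commute modulo $K$, then by Lemma \ref{lem cyclic} they generate a cyclic group modulo $N_s$.
Since $N_s/\ker\psi_s$ is central in $F/\ker\psi_s$, they commute in $\Gamma$.
So the class vanishes on all abelian subgroups of $F/K$, which gives ii).
\end{proof}

Theorem \ref{thm division} rests on an approximation result, Proposition \ref{pps approximation}.
Roughly, any homogeneous class function on the primitive elements of a free group agrees, modulo $p^{kr/2}$, with the power map of a central extension in which the orders of those elements have grown only by a factor $p^{111r}$.
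After the preliminaries (\S\ref{section background}), we prescribe powers of primitive elements (\S\ref{section powers}), construct subgroups in which return times can be recognized (\S\ref{section cells}), and obtain power maps from triangular representations (\S\ref{section functionals}).
These tools give the approximation (\S\ref{section approximation}) and then Theorem \ref{thm division} (\S\ref{section proof}).

\section{Background}\label{section background}
The prime $p$ is fixed, and $v$ is the $p$-adic valuation, with $v(0)=\infty$.
Subgroups of pro-$p$ groups are closed, homomorphisms are continuous, and $x^g=g^{-1}xg$.
We write $\Phi^j(H)$ for the iterated Frattini subgroups of $H$, and $H^*=H\setminus\Phi(H)$ for the set of primitive elements.
A function $f$ from $H^*$ to a $\Z_p$-module is \emph{homogeneous} if $f(x^n)=nf(x)$ for all $n\in\Z_p^\times$.

\subsection{Central extensions}\label{section central}
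Let $A$ be a central subgroup of a finite group $\Gamma$.
Each character of $A$ determines a class in $\M(\Gamma/A)$, and this class is trivial exactly when the character vanishes on $A\cap\Gamma'$ (cf.~\cite[Ch.~11]{isaacs}).
Thus a faithful character gives a class of order $|A\cap\Gamma'|$.
The class vanishes on every subgroup whose preimage in $\Gamma$ is abelian.

\subsection{Free pro-$p$ groups}
From now on \emph{free group} means free pro-$p$ group of finite rank.
We use the following standard facts (cf.~\cite{ribes}).
Open subgroups of a free group are free, and every primitive element belongs to a basis.
Homomorphisms from a free group to $\F_p$ and $\Q_p/\Z_p$ lift to $\Z_p$ and $\Q_p$ respectively.
A derivation into a pro-$p$ module can be prescribed arbitrarily on a basis.
Note also that a homomorphism $H\to\Z_p$ maps $\Phi^j(H)$ into $p^j\Z_p$.

If $H$ is open in $R$ and $x\in R$, the \emph{return} of $x$ to $H$ is $x^w$, where $w$ is the least positive integer with $x^w\in H$. This $w$ is a power of $p$.
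The next two lemmas are applications of Fox's calculus \cite{fox} of a familiar kind.

\begin{lem}\label{lem return}
Let $R$ be free, $H$ an open subgroup, and $y$ the return to $H$ of some $x\in R^*$. Then:
\begin{enumerate}[i)]
\item $y\in H^*$.
\item If $g\in R$ and $gyg^{-1}\in y^n\Phi(H)$ for some $n\in\Z_p^\times$, then $g\in H\gen{x}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $R_0$ be the core of $H$.
Choose a derivation $D:R\to\F_p[R/R_0]$, so that $D(gg')=D(g)+gD(g')$, with $D(x)=1$.
Let $\omega$ be the trivial coset in the right module $\F_p[H\backslash R]$.
The map $z\mapsto\omega D(z)$ is a homomorphism on $H$, and so it kills $\Phi(H)$.
It sends $y=x^w$ to $\sum_{i<w}\omega x^i$, a sum of distinct basis vectors. This proves i).

If $gyg^{-1}\in H$, its image is $\sum_{i<w}\omega gx^i$.
In ii) this is a nonzero multiple of $\sum_{i<w}\omega x^i$, whence $\omega g\in\omega\gen{x}$.
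\end{proof}

\begin{lem}\label{lem cyclic}
Let $N$ be an open normal subgroup of a free group $F$, and let $g,x\in F$ satisfy $gxg^{-1}\in x^n\Phi(N)$ with $n\in\Z_p^\times$.
Then $\gen{g,x}N/N$ is cyclic.
\end{lem}
\begin{proof}
Otherwise $x$ is primitive in the free group $\gen{g,x}N$.
Its return $y$ to $N$ satisfies $gyg^{-1}\in y^n\Phi(N)$.
By Lemma \ref{lem return} we get $g\in N\gen{x}$, a contradiction.
\end{proof}

\subsection{Roots of unity}
Fix $t\geq1$, and let $\Oo=\Z_p[\zeta]$ with $\zeta$ of order $p^t$.
By a \emph{root} we mean a power of $\zeta$.
A root $a$ of order $p^i$ has \emph{height} $\hgt a=i$.
For $i\geq 1$ let $P_i$ be the $p^i$-th cyclotomic polynomial, so that $P_i(a)=p$ if $\hgt a<i$.

For a set $S\subseteq\{1,\ldots,t\}$ with largest element $n$, put
$$W_S=\prod_{1\leq i\leq n,\ i\notin S}\frac{P_i}{p}\ .$$
For a function $f$ on the roots with height in $S$, define
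$$A_S(f)=-\sum_{\hgt a\in S}W_S(a)f(a)\ ,\qquad A'_S(f)=-\sum_{\hgt a\in S}W_S(a)^2f(a)\ .$$
The coefficients of $A_S$ lie in $p^{-n}\Oo$, and those of $A'_S$ in $p^{-2n}\Oo$.
These sums imitate evaluation at $1$, although they only use the heights in $S$.

\begin{lem}\label{lem averages}
Let $g\in\Oo[X]$.
\begin{enumerate}[i)]
\item $A_S(g)-g(1)\in p^{|S|}\Oo$, and $A'_S(g)-g(1)\in p^{2|S|-n}\Oo$.
\item Let $\eta\neq1$ be a root and $e\in\Z_p$, with $v(e)+\hgt\eta\notin S$.
Then $a^e\eta\neq1$ whenever $\hgt a\in S$. If moreover $g(1)=0$, then
$$A'_S\Bigl(a\mapsto\frac{g(a)}{1-a^e\eta}\Bigr)\in p^{2|S|-n-1}\Oo\ .$$
\end{enumerate}
\end{lem}
\begin{proof}
The sum of a polynomial of $\Oo[X]$ over all $a$ with $a^{p^n}=1$ lies in $p^n\Oo$.
The polynomial $W_S$ has denominator $p^{n-|S|}$, takes the value $1$ at $1$, and vanishes at the other such roots whose height is not in $S$.
Summing $W_Sg$ and $W_S^2g$ gives i).

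For ii) put $l=v(e)+\hgt\eta$. The equation $a^e\eta=1$ forces $\hgt a=l$, which proves the first assertion.
If $v(e)\geq n$, the denominator is the constant $1-\eta$, which divides $p$, and i) applies.

Otherwise we may assume $e=p^de'$, where $e'$ is a positive integer prime to $p$. Write $\eta=\eta_1^{e'}$ with $\eta_1$ a root.
In the local ring $\Oo[X]/(X^{p^n}-1)$, the element $1-X^e\eta$ is a unit multiple of $1-X^{p^d}\eta_1$, which divides $P_l$.
Hence there is $g_1\in\Oo[X]$ with
$$P_l(a)g(a)=g_1(a)(1-a^e\eta)\qquad\text{whenever } a^{p^n}=1\ ,$$
and $g_1(1)=0$.
If $l>n$, then $P_l(a)=p$, and we apply i) to $g_1$.
If $l\leq n$, then $W_S^2g_1/P_l$ is a polynomial in $p^{-2(n-|S|)}\Oo[X]$.
It vanishes at $1$ and at all roots of height at most $n$ outside $S$, so summing it gives the claim.
\end{proof}

\begin{lem}\label{lem signs}
Let $b_1,\ldots,b_n$ be elements of an abelian group, each of order greater than $n!$.
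After replacing some of them by their inverses, no nonempty subfamily has product $1$.
\end{lem}
\begin{proof}
Let $\Lambda\leq\Q^n$ be the span of the vectors $(e_i)\in\{0,\pm1\}^n$ with $\prod b_i^{e_i}=1$.
If the $i$-th standard vector were in $\Lambda$, Cramer's rule would give $b_i^\Delta=1$ for some $0<\Delta\leq n!$.
So there is a linear form which vanishes on $\Lambda$ and at no standard vector.
Invert those $b_i$ at which this form is negative.
\end{proof}

\section{Method}
\subsection{Prescribing the powers of primitive elements}\label{section powers}
Malestein and Putman \cite[Pr.~2.3]{mp}, answering a question of Farb and Hensel \cite{fh}, used homogeneous polynomials to control a power of every primitive element.
In their construction the power grows with the rank.
We need a power independent of the rank, and obtain it from an orbit sum like the one in the Evens norm.
For a free group $M$, put $\Psi(M)=\Phi(M)^p\gamma_p(\Phi(M))$. This is an open characteristic subgroup contained in $\Phi^2(M)$.

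\begin{lem}\label{lem one digit}
Let $M$ be free, and let $\varepsilon:M^*\to\F_p$ be homogeneous and constant on cosets of $\Phi(M)$.
There is a homomorphism $f:\Psi(M)\to\F_p$ with $f(x^{p^2})=\varepsilon(x)$ for all $x\in M^*$.
\end{lem}
\begin{proof}
Given homomorphisms $\ell_1,\ldots,\ell_p:\Phi(M)\to\F_p$, map the free group $\Phi(M)$ to the unitriangular matrices of size $p+1$ with superdiagonal $\ell_1,\ldots,\ell_p$.
Then $\Psi(M)$ is mapped into the centre.
So the corner entry is a homomorphism on $\Psi(M)$, and its value at $z^p$ is $\ell_1(z)\cdots\ell_p(z)$ for $z\in\Phi(M)$.
It is therefore enough to write $\varepsilon(x)$ as a sum of such products evaluated at $z=x^p$.

Put $\bar M=M/\Phi(M)$.
By additivity, assume that $\varepsilon$ is supported on a subgroup $C$ of order $p$ of $\bar M$.
On $C$ it agrees with a homomorphism $\varphi:M\to\F_p$.
Choose a derivation $D:M\to\F_p[\bar M]$ with augmentation $\varphi$.
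Its coefficients $D_u$, for $u\in\bar M$, are homomorphisms on $\Phi(M)$.
Consider
$$\sum_{Y\in\bar M/C}\ \prod_{u\in Y}D_u(x^p)\ ,\qquad\text{where}\quad D(x^p)=(1+x+\cdots+x^{p-1})D(x)\ .$$
If the image of $x$ is not in $C$, then $x$ permutes the cosets $Y$ freely and preserves the products, so the sum is $0$.
If the image of $x$ generates $C$, then each of the $p$ factors for $Y$ equals $\sum_{u\in Y}D_u(x)$, so the sum is $\varphi(x)$.
\end{proof}

\begin{pps}\label{pps powers}
Let $H$ be free, $J\geq1$, and $o=p^{4J}$.
Let $u:H^*\to\Z/p^J$ be homogeneous and constant on cosets of $\Phi^J(H)$.
There are an open normal subgroup $N\leq\Phi^{4J}(H)$ of $H$, with $\exp H/N$ dividing $o$, and a homomorphism $f:N\to\Z_p$, such that
$$f(y^o)\equiv u(y)\pmod{p^J}\qquad\text{for all }y\in H^*\ .$$
In particular, every $y\in H^*$ has order exactly $o$ modulo $N$.
\end{pps}
\begin{proof}
Put $N_0=\Phi^J(H)$, $N_{j+1}=\Psi(\Phi(N_j))$, and $o_j=p^{J+3j}$.
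Then $N_j\leq\Phi^{J+3j}(H)$, and $\exp H/N_j$ divides $o_j$.
Starting from $f_0=0$, we construct homomorphisms $f_j:N_j\to\Z_p$ with $f_j(y^{o_j})\equiv u(y)\pmod{p^j}$.

Given $f_j$ with $j<J$, put $M=\Phi(N_j)$, and define the homogeneous function
$$\varepsilon(y)=p^{-j}\bigl(u(y)-f_j(y^{o_j})\bigr)\bmod p\ .$$
For fixed $y$ and for $z\in N_j$, we have
$$f_j((yz)^{o_j})-f_j(y^{o_j})=\sum_{i<o_j}f_j(z^{y^i})\ .$$
This is a homomorphism in $z$, with values in $p^j\Z_p$ because $u(yz)=u(y)$.
It maps $M$ into $p^{j+1}\Z_p$, so $\varepsilon$ is constant on cosets of $M$.

The return of $y$ to $M$ is $y^w$, where $w=po_j$. We claim that $y^w\Phi(M)$ determines $\varepsilon(y)$.
Suppose $y_1^w\in y^w\Phi(M)$.
Then $y_1$ centralizes $y^w$ modulo $\Phi(M)$, so $y_1\in y^nM$ for some $n$ by Lemma \ref{lem return}.
Take a homomorphism $\varphi:H\to\Z_p$ with $\varphi(y)=1$.
Since $\varphi/w$ maps $M$ to $\Z_p$, we obtain $\varphi(y_1)\equiv1\pmod p$.
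Thus $n\equiv1\pmod p$ and $\varepsilon(y_1)=\varepsilon(y)$, as claimed.

Hence $y^w\Phi(M)\mapsto\varepsilon(y)$, extended by zero, is a function to which Lemma \ref{lem one digit} applies.
Lift the resulting homomorphism to $f':N_{j+1}\to\Z_p$, and put $f_{j+1}=p^{-3}f_j+p^jf'$.
This takes values in $\Z_p$ because $N_{j+1}\leq\Phi^3(N_j)$, and it satisfies the next congruence.
Finally, take $N=N_J$ and $f=f_J$.
\end{proof}

\subsection{Cells and return times}\label{section cells}
For the rest of the paper we fix $k\geq1$ and put
$$r=10^4k^3\ ,\qquad t=r^2\ ,\qquad m=p^{kr/2}\ .$$
The next lemma provides subgroups in which the length of a return can be estimated from its image in a quotient of small exponent.

\begin{lem}\label{lem cells}
Let $R$ be free, and let $V\leq\Phi(R)$ be open and normal in $R$.
Then $R^*$ is a disjoint union of finitely many \emph{cells}. Each cell is the union of the conjugates of a set
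$$C=\bigcup_{n\in\Z_p^\times}x_0^n\,\Phi(H)\ ,$$
where $x_0\in R^*$ and $H$ is an open subgroup with $x_0\in H\leq\gen{x_0}V$.
For each cell there are a homomorphism $\chi:R\to\Z_p$ with $\chi(x_0)=1$, and a function $\hat d:H^*\to r\Z$, such that:
\begin{enumerate}[i)]
\item If $z\in R$ and $z^\tau\in V$ for a $p$-power $\tau\geq p^t$, then $z^{\tau p^r}\in H$.
\item $\hat d$ is constant on cosets of $H'H^{p^r}$, and $\hat d(y^n)=\hat d(y)$ for $n\in\Z_p^\times$.
\item If $y$ is the return to $H$ of an element of $R^*$, and $d=v(\chi(y))$, then either $d\geq t$ or $\hat d(y)\leq d\leq\hat d(y)+3r$.
\end{enumerate}
\end{lem}
\begin{proof}
For each line of $R/\Phi(R)$, choose a homomorphism $\chi:R\to\Z_p$ which is nonzero modulo $p$ on that line.
Given $x_0\in R^*$, take the $\chi$ of its line. Put $t_j=(r-j)r$, and define
$$H_0=\gen{x_0}V\ ,\qquad K_j=H_j\cap\chi^{-1}(p^{t_j}\Z_p)\ ,\qquad H_{j+1}=\gen{x_0}\Phi(K_j)\qquad(0\leq j<r)\ .$$
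Let $H=H_r$.
Every element of $C$ lies on the line of $x_0$, and generates each of the cyclic groups $H_0/V$ and $H_{j+1}/\Phi(K_j)$.
So it yields the same chain and the same set $C$.
Conjugate elements yield conjugate chains.
Therefore the cells form a partition of the compact set $R^*$ into open sets, and they are finitely many.
Replacing $x_0$ by a power, we may assume $\chi(x_0)=1$.

In i) we have $z^{\tau p^j}\in K_j$ for all $j<r$, by induction, and the assertion follows.

For $y\in H^*$, let $\iota(y)$ be the least $j$ with $y\notin H_j'H_j^{p^r}$; thus $\iota(y)\leq r$.
Put $\hat d(y)=0$ if $v(\chi(y))<r$, and $\hat d(y)=t_{\iota(y)}$ otherwise.
Then ii) holds.

For iii), let $y_j$ be the return of $x\in R^*$ to $H_j$, and let $d_j=v(\chi(y_j))$. Thus $y=y_r$ and $d=d_r$.
If $x\in H_0$, then $\chi(x)$ is a unit. In particular $d=\hat d(y)=0$ when $x\in H$.
Otherwise, let $i$ be the least index with $x\notin H_i$. We claim that
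\begin{equation}\label{eq lengthening}
d_{j+1}=\max\{d_j,t_j\}+1\qquad\text{for } i\leq j<r\ .
\end{equation}
Indeed, $y_j$ is primitive in $H_j$, and $p$ divides $\chi(y_j)$. Let $z$ be its return to $K_j$.
If $z\in H_{j+1}$, then $x_0$ centralizes $z$ modulo $\Phi(K_j)$.
Lemma \ref{lem return} then gives $x_0\in K_j\gen{y_j}$, which contradicts $\chi(x_0)=1$.
So $y_{j+1}=z^p$, and \eqref{eq lengthening} follows.

If $i=0$, then $d\geq t_0=t$.
Let $i\geq1$. Since $x\in H_{i-1}$, we have $d_i\leq t_{i-1}+1$, and \eqref{eq lengthening} gives
$$t_i\leq d\leq t_i+2r\ .$$
If $d<r$ there is nothing more to prove.
If $d\geq r$, then $y=x^{p^d}$ lies in $H_j^{p^r}$ for every $j<i$.
On the other hand, for $j>i$ we have $y=y_j^{p^{r-j}}$ by \eqref{eq lengthening}. This is not in $H_j'H_j^{p^r}$, because $y_j$ is primitive in $H_j$.
Hence $\iota(y)\in\{i,i+1\}$, and $\hat d(y)$ is $t_i$ or $t_i-r$.
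\end{proof}

\subsection{Power functionals}\label{section functionals}
For a free group $R$ and a $p$-power $\tau$, let $R_\tau$ be the subgroup generated by the elements $x^\tau$ with $x\in R^*$.
It is characteristic in $R$.

\begin{dfn}
A \emph{power functional of period $\tau$} is an $R$-invariant homomorphism $\lambda$ from $R_\tau$ to $\Q_p$, or to $\Q_p(\zeta)$.
Its \emph{slope} is the homogeneous class function
$$\bar\lambda(x)=\lambda(x^\tau)/\tau\qquad(x\in R^*)\ .$$
It has \emph{size at most $e$} if, for every $B\geq0$, there is an open normal subgroup $U$ of $R$ such that $\exp R/U$ divides $p^{e+B}$ and $\lambda(U\cap R_\tau)\subseteq p^B\Oo$.
\end{dfn}

By restriction, the period can be increased without changing the slope or the bound on the size.
A linear combination of functionals of size at most $e$, with coefficients in $p^{-n}\Oo$, has size at most $e+n$, however many terms it has.

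\begin{lem}\label{lem triangular}
Let $N$ be open in the free group $R$.
Let $\rho$ be an upper triangular representation of $N$ over $\Oo$, with indices $0,\ldots,L$ and diagonal characters $\alpha_0,\ldots,\alpha_L$, where $\alpha_0=\alpha_L=1$.
Suppose that, whenever $z=x^w$ is the return to $N$ of some $x\in R^*$, the integer $w$ divides $\tau$ and $\alpha_0(z),\ldots,\alpha_{L-1}(z)$ are distinct roots of order dividing $\tau/w$.
For such $z$ put
\begin{equation}\label{eq chains}
\mu_\rho(z)=\sum_{0=j_0<j_1<\cdots<j_l=L}\ \frac{\rho(z)_{j_0j_1}\cdots\rho(z)_{j_{l-1}j_l}}{\prod_{0<i<l}\bigl(1-\alpha_{j_i}(z)\bigr)}\ .
\end{equation}
Then there is a power functional $\lambda_\rho$ of period $\tau$ with
$$\bar\lambda_\rho(x)=\sum_{g\in N\backslash R/\gen{x}}\mu_\rho(z_g)\ ,$$
where $z_g$ is the return of $gxg^{-1}$ to $N$.
Moreover, $\lambda_\rho$ takes values in $p^B\Oo$ on the elements of $R_\tau$ that lie in the core of the kernel of $\rho$ modulo $p^B$.
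\end{lem}
\begin{proof}
Write $\rho(z)$ in blocks of sizes $1$, $L-1$, $1$:
$$\rho(z)=\begin{pmatrix}1&X&c\\0&M&Y\\0&0&1\end{pmatrix}\ .$$
The matrix $M$ has distinct eigenvalues, none equal to $1$. So $M^{\tau/w}=1$, and $1-M$ is invertible.
Summing geometric series, we find
$$\rho(z)^{\tau/w}=1+\frac{\tau}{w}\bigl(c+X(1-M)^{-1}Y\bigr)e_{0L}=1+\frac{\tau}{w}\,\mu_\rho(z)\,e_{0L}\ .$$
Hence $R_\tau\leq N$, and $\rho(R_\tau)$ consists of matrices $1+*\,e_{0L}$, which commute with $\rho(N)$.
It follows that
$$\lambda_\rho(y)=\sum_{g\in N\backslash R}\rho(gyg^{-1})_{0L}$$
is a well-defined $R$-invariant homomorphism on $R_\tau$, and the last assertion is clear.
If $z_g=gx^wg^{-1}$, the double coset $Ng\gen{x}$ consists of $w$ cosets.
Each of them contributes $(\tau/w)\mu_\rho(z_g)$ to $\lambda_\rho(x^\tau)$.
\end{proof}

\subsection{Approximation of class functions}\label{section approximation}

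\begin{pps}\label{pps approximation}
Let $R$ be free, and let $V\leq R'R^m$ be an open normal subgroup with $\exp R/V$ dividing $p^e$.
Let $\tau\geq p^t$ be a $p$-power with $R_\tau\leq V$.
Let $\theta:R^*\to\Z/m$ be a homogeneous class function which is constant on cosets of $V$.
Then there is a $\Q_p$-valued power functional $\lambda$, of period $\tau p^{111r}$ and size at most $e+6t$, whose slope takes values in $\Z_p$ and satisfies
$$\bar\lambda\equiv\theta\pmod m\ .$$
\end{pps}

The point is that the gain $m=p^{kr/2}$ involves $k$, whereas the cost $p^{111r}$ is a fixed power of $p^r$.

\begin{proof}
Apply Lemma \ref{lem cells}.
On a cell we have $\theta(x)=\chi(x)\theta(x_0)$, because $H\leq\gen{x_0}V$ and $\chi(V)\subseteq m\Z_p$.
So it suffices to fix a cell and find a functional whose slope is congruent modulo $m$ to $\chi$ on the cell, and to $0$ outside it.
We may allow values in $\Q_p(\zeta)$, and apply at the end a $\Z_p$-linear projection $\Oo\to\Z_p$ fixing $1$.

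\medskip
\emph{Step I. Moving the returns into gaps.}
Call a positive integer a \emph{gap} if it is congruent to one of $1,\ldots,5r$ modulo $20r$.
Put $J=22r$ and $o=p^{4J}$.

For $y\in H^*$, let $s(y)\in[0,20r)$ be the remainder of $\hat d(y)$ modulo $20r$.
Choose homomorphisms $\varphi_y:H\to\Z_p$, depending only on the line of $y$ in $H/\Phi(H)$, such that $\varphi_y(y)$ is a unit.
Define $u:H^*\to\Z/p^J$ by
$$u(y)=0\quad\text{for }y\in C\ ,\qquad\quad u(y)=p^{s(y)}\varphi_y(y)\quad\text{for }y\notin C\ .$$
This is a homogeneous class function, constant on cosets of $\Phi^J(H)$.
Let $N$ and $f$ be given by Proposition \ref{pps powers}.
If $y$ is the return to $H$ of an element of $R^*$, then the return of that element to $N$ is $y^o$.
We call such a $y$ \emph{inner} if $y\in C$, and \emph{outer} otherwise.

Let $y$ be outer, and let $b$ be a root with $20r<\hgt b\leq22r$.
Then $b^{u(y)}$ has height $\hgt b-s(y)>0$.
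Since $20r$ divides $\hat d(y)-s(y)$, Lemma \ref{lem cells} iii) shows that
\begin{equation}\label{eq gap}
b^{u(y)}\neq1\ ,\quad\text{and}\quad v(\chi(y))+\hgt b^{u(y)}\ \text{ is a gap or exceeds } t\ .
\end{equation}

\medskip
\emph{Step II. A polynomial which sums to $1$ over the inner returns.}
A \emph{letter of frequency $b$}, where $b$ is a root of height at most $J$, is a pair $(\beta,\xi)$ as follows.
The map $\beta$ is a character of $N$ of the form $z\mapsto b^{f(gzg^{-1})}$ with $g\in H$, and $\xi:N\to\Oo$ is a continuous map satisfying
$$\xi(zz')=\xi(z)\beta(z')+\xi(z')\ .$$
Because $u$ is a class function, $\beta(y^o)=b^{u(y)}$ for every $y\in H^*$.

For a homomorphism $\ell:N\to\Z_p$, let $(b^f,\ell_b)$ be the letter for which $\ell_b$ agrees with $\ell$ on a fixed basis of $N$.
This construction can be made over $\Z_p[X]/(X^{p^J}-1)$.
So $\ell_b(z)$ is a polynomial in $b$ over $\Z_p$, with value $\ell(z)$ at $b=1$.

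We use two homomorphisms $N\to\Z_p$.
The first is $\omega=\chi/o$.
For the second, take a derivation $D:H\to\Z_p[H/N]$ with augmentation $\chi$, and let $\ell(z)$ be the coefficient of $1$ in $D(z)$.
For $x\in H^*$ and $g\in H$ we have $D(gx^og^{-1})=g(1+x+\cdots+x^{o-1})D(x)$. Hence
\begin{equation}\label{eq partition}
\sum_{g\in H/N\gen{x}}\ell(gx^og^{-1})=\chi(x)\ .
\end{equation}

Let $I$ and $I'$ be the sets of integers in $(20r+k^2,21r]$ and $(21r+k^2,22r]$ respectively.
Fix a transversal $\mathcal T$ of $N$ in $H$, and define on $N$ the functions
\begin{gather*}
\nu(z)=A_I\bigl(b\mapsto\ell_b(z)\,\omega_{b^{-1}}(z)\bigr)\cdot A_{I'}\bigl(b\mapsto\omega_b(z)\,\omega_{b^{-1}}(z)\bigr)\ ,\\
\sigma(z)=\frac1o\sum_{g\in\mathcal T}\nu(gzg^{-1})\ ,\qquad\quad \Pi=\nu\cdot\sum_{i=0}^{k-1}(1-\sigma)^i\ .
\end{gather*}

Let $x\in C$ with $\chi(x)=1$, and put $z_g=gx^og^{-1}$ for $g\in H$.
The characters $b^f$ are trivial at $z_g$.
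So conjugating $z_g$ by an element of $N$ multiplies the factors of frequencies $b$ and $b^{-1}$ by mutually inverse scalars.
Thus $\nu(z_g)$ depends only on the coset $gN\gen{x}$.
It follows that $\sigma(z_g)$ is independent of $g$, and equals
$$\sigma_0=\sum_{g\in H/N\gen{x}}\nu(z_g)\ .$$
Since $\omega(z_g)=1$ and $|I|=|I'|\geq r/2$, Lemma \ref{lem averages} gives $\nu(z_g)\equiv\ell(z_g)\pmod{p^{r/2}}$.
By \eqref{eq partition}, $\sigma_0\equiv1\pmod{p^{r/2}}$. Therefore
\begin{equation}\label{eq amplified}
\sum_{g\in H/N\gen{x}}\Pi(z_g)=1-(1-\sigma_0)^k\equiv1\pmod m\ .
\end{equation}

Expand $\Pi$ as a linear combination of monomials $\xi_1\cdots\xi_L$ in letters.
The coefficients lie in $(op^{2J})^{-k}\Oo=p^{-132kr}\Oo$.
Each monomial has $L=4n$ letters, for some $1\leq n\leq k$, and they come in pairs with mutually inverse characters.
The frequencies are $b_1^{\pm1},\ldots,b_n^{\pm1}$, with heights in $I$, and $c_1^{\pm1},\ldots,c_n^{\pm1}$, with heights in $I'$.

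\medskip
\emph{Step III. Representations attached to a monomial.}
Apply Lemma \ref{lem signs} to the $b_i$ modulo the roots of height at most $20r$, and to the $c_i$ modulo the roots of height at most $21r$.
This is possible because $p^{k^2}>k!$.
Having made the resulting inversions, number the letters $(\beta_j,\xi_j)$ so that their frequencies are, in order,
$$b_1,\ldots,b_n,\quad c_1,\ldots,c_n,\quad b_n^{-1},\ldots,b_1^{-1},\quad c_n^{-1},\ldots,c_1^{-1}\ .$$
Let $\pi_j$ be the product of the first $j$ frequencies.
Then $\pi_0,\ldots,\pi_{L-1}$ are the products $b_1\cdots b_i\,c_1\cdots c_{i'}$, where $(i,i')$ goes once around the boundary of the square $[0,n]^2$.
By the choice of the inversions,
\begin{equation}\label{eq square}
20r<\hgt(\pi_j/\pi_{j'})\leq22r\qquad\text{for }0\leq j'<j<L\ .
\end{equation}

Put $T=200kr$, so that $t=50k^2T$.
Let $S_1$ be the set of non-gaps in $(4kT,t]$.
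For $2\leq j<L$, let $S_j$ be the set of non-gaps in $((j-1)T,jT]$.
These sets are disjoint, the largest element of $S_1$ is $t$, and
\begin{equation}\label{eq sizes}
2|S_1|-t=t/2-6kT\geq19k^2T\ ,\qquad\quad |S_j|=150kr\quad(j\geq2)\ .
\end{equation}

Let $a=(a_1,\ldots,a_{L-1})$ be roots with $\hgt a_j\in S_j$, and put $a_0=a_L=1$.
Define characters $\alpha_j=a_j^{\omega}\,\beta_1\cdots\beta_j$ of $N$; note that $\alpha_0=\alpha_L=1$.
Define a representation $\rho_a$ by its values on the basis elements $z$ of $N$:
$$\rho_a(z)=\sum_{j=0}^L\alpha_j(z)\,e_{jj}+\sum_{j=1}^L(\beta_1\cdots\beta_{j-1})(z)\,\xi_j(z)\,e_{j-1,j}\ .$$
The same definition makes sense when the $a_j$ are indeterminates subject to $a_j^{p^t}=1$.
So, for every $z\in N$, the entries of $\rho_a(z)$ are polynomials in $a$ over $\Oo$.
At $a=(1,\ldots,1)$ the entry $(j-1,j)$ is $(\beta_1\cdots\beta_{j-1})(z)\,\xi_j(z)$, by the rule defining a letter.

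We check the hypotheses of Lemma \ref{lem triangular} for the period $\tau'=\tau p^rop^J=\tau p^{111r}$.
Let $y=x^w$ be the return of $x\in R^*$ to $H$. Then $w$ divides $\tau p^r$, and
$$\alpha_j(y^o)=a_j^{\chi(y)}\,\pi_j^{u(y)}\ .$$
The integer $\tau'/(wo)$ is a multiple of $p^J$, and its product with $\chi(y)=w\chi(x)$ is a multiple of $p^t$.
So it kills all these roots.

It remains to see that they are distinct for $0\leq j<L$.
If $j'<j<L$, the height of $a_j/a_{j'}$ is the larger of the two heights, hence a non-gap between $1$ and $t$.
For inner $y$ this suffices, since $\chi(y)$ is a unit and $u(y)=0$.
For outer $y$, put $b=\pi_j/\pi_{j'}$. An equality $\alpha_j(y^o)=\alpha_{j'}(y^o)$ would force
$$\hgt(a_j/a_{j'})=v(\chi(y))+\hgt b^{u(y)}\ ,$$
contrary to \eqref{eq square} and \eqref{eq gap}.
Thus the functionals $\lambda_{\rho_a}$, of period $\tau'$, are defined.

\medskip
\emph{Step IV. Averaging over $a$.}
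Let $\mathcal A$ be the operation which multiplies a function of $a$ by $\prod_{0<j<L}(1-a_j)$, and then applies $A'_{S_1}$ in the variable $a_1$ and $A_{S_j}$ in each of the other variables $a_j$.
We claim that, modulo $p^{150kr}\Oo$,
\begin{equation}\label{eq selection}
\mathcal A\bigl(\mu_{\rho_a}(y^o)\bigr)\equiv
\begin{cases}
\xi_1(y^o)\cdots\xi_L(y^o)&\text{if $y$ is inner and $\chi(y)=1$,}\\
0&\text{if $y$ is outer.}
\end{cases}
\end{equation}

In the first case $\alpha_j(y^o)=a_j$. By \eqref{eq chains}, the function $\prod(1-a_j)\cdot\mu_{\rho_a}(y^o)$ is a polynomial in $a$ over $\Oo$.
At $a=(1,\ldots,1)$ only the chain through all the indices survives, and it contributes $\xi_1(y^o)\cdots\xi_L(y^o)$.
The claim follows from Lemma \ref{lem averages} i) and \eqref{eq sizes}.

In the second case the same function is an $\Oo$-linear combination of products $\prod_jF_j(a_j)$, where each $F_j(a_j)$ has one of the forms
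$$a_j^i(1-a_j)\qquad\text{or}\qquad\frac{a_j^i(1-a_j)}{1-a_j^{\chi(y)}\pi_j^{u(y)}}\ .$$
By \eqref{eq square} and \eqref{eq gap}, Lemma \ref{lem averages} applies to $F_1$. With \eqref{eq sizes} it gives
$$A'_{S_1}(F_1)\in p^{19k^2T-1}\Oo\ .$$
For $j\geq2$ the values of $F_j$ lie in $p^{-1}\Oo$, so that $A_{S_j}(F_j)\in p^{-4kT}\Oo$.
There are fewer than $4k$ such factors.
The product therefore lies in $p^{3k^2T-1}\Oo\subseteq p^{150kr}\Oo$, which proves \eqref{eq selection}.

\medskip
\emph{Step V. Conclusion.}
In the expansion of $\Pi$, replace each monomial by the corresponding functional $\mathcal A(\lambda_{\rho_a})$, and call the result $\lambda$.
By Lemma \ref{lem triangular}, $\bar\lambda(x)$ is a sum over the double cosets $Ng\gen{x}$.
Let $y_g$ be the return of $gxg^{-1}$ to $H$.
By \eqref{eq selection} and the bound on the coefficients of $\Pi$, the term of $g$ is congruent modulo $m$ to $0$ if $y_g$ is outer, and to $\Pi(y_g^o)$ if $y_g$ is inner with $\chi(y_g)=1$.

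If $y_g$ is inner, then $\chi(y_g)$ is a unit, so $y_g=gxg^{-1}$ and $x$ lies in the cell.
Hence $\bar\lambda\equiv0\pmod m$ outside the cell.
For $x$ in the cell we may assume, by conjugation and homogeneity, that $x\in C$ and $\chi(x)=1$.
By Lemma \ref{lem return} ii), $y_g$ is then inner exactly when $g\in H$.
So $\bar\lambda(x)\equiv1\pmod m$ by \eqref{eq amplified}.

Finally we estimate the size.
By Lemma \ref{lem cells} i), the $p^{e+t+r}o$-th power of every element of $R$ lies in $N$.
The image of $\rho_a$ modulo $p^B$ has exponent dividing $p^{t+4k+B}$.
Hence $\lambda_{\rho_a}$ has size at most $e+2t+89r+4k\leq e+3t$.
The coefficients expressing $\lambda$ in terms of the $\lambda_{\rho_a}$ lie in $p^{-3t}\Oo$, since $132kr+16k^2T+2t\leq3t$.
So $\lambda$ has size at most $e+6t$.
\end{proof}

\subsection{Proof of the division theorem}\label{section proof}
\begin{proof}[\bf Proof of Theorem \ref{thm division}]
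Lift $\psi$ to a homomorphism $\tilde\psi:R\to\Q_p$.
Put $\tau_j=p^{t+112rj}$, so that $\tau_r=\tau$. Note that $m^r=Q$, and that $m$ divides every $\tau_j$.

For $0\leq j\leq r$ we construct $\Q_p$-valued power functionals $\lambda_j$ on $R$, of period $\tau_j$ and size at most $e_j=121kr^2j$.
Their slopes will take values in $\Z_p$, and $\mu_j=\tilde\psi+\bar\lambda_j$ will satisfy
\begin{equation}\label{eq invariance}
\mu_j(x^g)-\mu_j(x)\in m^j\Z_p\qquad\text{for all }x\in R^*,\ g\in F\ .
\end{equation}
We start with $\lambda_0=0$.

Suppose $\lambda_j$ is given. Write $\tau Q=p^B$, so that $B\leq114kr^2$.
There is an open subgroup $U\leq R'R^{\tau Q}$, normal in $F$, such that
\begin{equation}\label{eq conductor}
\exp R/U\ \ |\ \ p^{e_j+B}\ ,\qquad\quad\lambda_j(U\cap R_{\tau_j})\subseteq\tau Q\Z_p\ .
\end{equation}
Indeed, take the subgroup provided by the size of $\lambda_j$, and intersect its $F$-conjugates with $R'R^{\tau Q}$.
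Put $N=R_{\tau_j}U$.
Evaluating on the generators $x^{\tau_j}$, we deduce from \eqref{eq invariance} that
\begin{equation}\label{eq invariance on powers}
(\tilde\psi+\lambda_j)(z^g)-(\tilde\psi+\lambda_j)(z)\in\tau_jm^j\Z_p\qquad(z\in R_{\tau_j},\ g\in F)\ .
\end{equation}
Also, $z\mapsto\tilde\psi(z^g)-\tilde\psi(z)$ is a homomorphism $R\to\Z_p$. Therefore
\begin{equation}\label{eq invariance on U}
\tilde\psi(z^g)-\tilde\psi(z)\in\tau Q\Z_p\qquad(z\in U,\ g\in F)\ .
\end{equation}

\medskip
\emph{The inductive step.}
Let $j<r$, and define
$$c_g(x)=m^{-j}\bigl(\mu_j(x^g)-\mu_j(x)\bigr)\bmod m\ .$$
This function is homogeneous in $x$, depends on $g$ only modulo $R$, and satisfies
$$c_{gg'}(x)=c_{g'}(x^g)+c_g(x)\ .$$
It depends on $x$ only modulo $N$.
Indeed, for $z\in R_{\tau_j}$ the $R$-invariance of $\lambda_j$ gives $\mu_j(xz)=\mu_j(x)+(\tilde\psi+\lambda_j)(z)$, and \eqref{eq invariance on powers} applies.
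For $z\in U$, \eqref{eq conductor} gives $\mu_j(xz)\equiv\mu_j(x)+\tilde\psi(z)\pmod Q$, and \eqref{eq invariance on U} applies.

The group $F\times\Z_p^\times$ acts on the set $R^*/\Phi(N)$ by conjugation and powers.
Suppose that $(g,n)$ fixes the coset of $x$. We claim that $n\equiv1\pmod m$ and $c_g(x)=0$.
By Lemma \ref{lem cyclic}, both $g$ and $x$ are congruent modulo $N$ to powers of a single element of $F$.
These two powers commute, and they may replace $g$ and $x$ in $c_g(x)$. So $c_g(x)=0$.
Moreover $x^n\equiv x\pmod N$, and $N\leq R'R^m$, whence $n\equiv1\pmod m$.

Choose representatives $x_i$ for the orbits. By the claim, the rule
$$\theta\bigl((x_i^g)^n\,\Phi(N)\bigr)=n\,c_g(x_i)$$
defines a homogeneous function $\theta:R^*\to\Z/m$.
It satisfies $\theta(x^g)-\theta(x)=c_g(x)$, and in particular it is a class function for $R$.

Apply Proposition \ref{pps approximation} with $V=\Phi(N)$ and the $p$-power $p\tau_j$.
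We obtain a functional $\lambda$ of period $\tau_{j+1}$ with $\bar\lambda\equiv\theta\pmod m$.
Its size is at most $e_j+B+1+6t\leq e_{j+1}$.
Then $\lambda_{j+1}=\lambda_j-m^j\lambda$ satisfies \eqref{eq invariance} for $j+1$.

\medskip
\emph{The last step.}
Take $j=r$, with $U$ and $N=R_\tau U$ as above, and define
$$\psi'(zz')=\frac{\tilde\psi(zz')+\lambda_r(z)}{\tau Q}\bmod\Z_p\qquad(z\in R_\tau,\ z'\in U)\ .$$
By \eqref{eq conductor}, this is a well-defined homomorphism on $N$.
It is $F$-invariant by \eqref{eq invariance on powers} and \eqref{eq invariance on U}.
Since $e_r+B\leq122kr^3$, we have i).
Since $R_\tau\leq N\leq R'R^\tau$, we have ii).
Finally, for $x\in R^*$, the element $Q\psi'(x^\tau)$ is the class of $\tilde\psi(x)+\bar\lambda_r(x)$ modulo $\Z_p$. This class is $\psi(x)$, which proves iii).
\end{proof}

\end{document}
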